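\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
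\newcommand{\one}{\mathbf{1}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vn}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RT}{RT}
\DeclareMathOperator{\rank}{rank}

\title{Localization of arbitrary anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18M20, 18M15, 20F36, 16T25, 46L37, 81P68}
\keywords{braided fusion category, Yang--Baxter operator, localization, dimension field, Temperley--Lieb category, hyperfinite factor, topological quantum computation}

\begin{document}

\begin{abstract}
Let $X$ be an object of a unitary braided fusion category. A localization of $X$ in a monoidal category $\cD$ is a Yang--Baxter operator on an object of $\cD$ whose braid group representations satisfy exactly the same linear relations as those of $X$. We solve the localization problem over every unitary fusion category $\cD$. A localization exists if and only if the Frobenius--Perron dimension of the fusion category generated by $X$ lies in the number field generated by the dimensions of the objects of $\cD$. In particular, every anyon is localized in a Temperley--Lieb category $SU(2)_k$, and we determine the possible levels. The case of vector spaces is the unitary localization conjecture of Rowell and Wang, in both directions. We also prove that every anyon is localized by a unitary Yang--Baxter operator in the tensor square of the hyperfinite $\mathrm{II}_1$ factor, whose normalized traces give the Reshetikhin--Turaev invariants. For the Fibonacci anyon this operator has order ten and its braid group images are universal for quantum computation.
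\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A topological quantum computer operates by braiding anyons. If the anyon is an object $X$ of a unitary braided fusion category $\cC$, then the available gates are described by the homomorphisms
\[
\rho^X_n\colon\C B_n\longrightarrow\End_\cC(X^{\otimes n}),\qquad
\sigma_i\longmapsto\id_X^{\otimes(i-1)}\otimes c_{X,X}\otimes\id_X^{\otimes(n-i-1)},
\]
where $B_n$ is the braid group and $c$ is the braiding. The spaces on which these gates act are not tensor powers of a vector space. Rowell and Wang asked whether the gates can nevertheless be reproduced on a chain of identical sites, by one operator that acts on two neighboring sites \cite{RW12}.

We formulate the question for sites of an arbitrary kind. Let $\cM$ be a $\C$-linear monoidal category. A \emph{Yang--Baxter operator} in $\cM$ is an automorphism $R$ of $W\otimes W$, for a nonzero object $W$, such that the morphisms
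\[
\rho^R_n(\sigma_i):=\id_W^{\otimes(i-1)}\otimes R\otimes\id_W^{\otimes(n-i-1)}
\]
satisfy the braid relations. The pair $(W,R)$ is a \emph{localization of $X$ in $\cM$} if $\rho^R_n$ and $\rho^X_n$ have the same kernel in $\C B_n$ for all $n\geq2$. It is \emph{unitary} if $\cM$ is a $C^*$-category and $R$ is unitary. The category $\cM$ need not be braided, and if it is, $R$ need not be its braiding. For the category $\Vect$ of finite-dimensional vector spaces this is the notion of \cite{RW12,GHR13}, and the expected answer is the following.

\begin{conjecture}[Rowell--Wang \cite{RW12,RW18}]\label{conj:RW}
A simple object $X$ of a unitary braided fusion category has a unitary localization in $\Vect$ if and only if $\FPdim(X)^2$ is an integer.
\end{conjecture}

Galindo recently proved the `if' direction, also for categories that are not unitary \cite{Gal26}, and left the converse open. The converse was known when the braids generate the algebras $\End_\cC(X^{\otimes n})$ \cite[Theorem~4.5]{RW12}.

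The anyons covered by Galindo's theorem are exactly those that the Property~F conjecture predicts to have finite braid group images \cite{NR11}. Thus the theorem does not reach the anyons known to be universal by braiding, such as the Fibonacci anyon. In this paper we determine which fusion categories can supply the sites for a given anyon, and we find one site algebra that works for all anyons.

\subsection*{The localization theorem}
The \emph{dimension field} $\K(\cD)$ of a fusion category $\cD$ is the number field generated by the Frobenius--Perron dimensions of its objects \cite{GS19}. We write $\langle X\rangle$ for the fusion subcategory generated by $X$.

\begin{theorem}\label{thm:main}
Let $X$ be a nonzero object of a unitary braided fusion category, and let $\cD$ be a unitary fusion category. The following conditions are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The object $X$ has a unitary localization in $\cD$.
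\item The object $X$ has a localization in $\cD$.
\item The number $\FPdim(\langle X\rangle)$ belongs to $\K(\cD)$.
\item For every simple constituent $Y$ of $X$, the number $\FPdim(Y)^2$ belongs to $\K(\cD)$.
\end{enumerate}
\end{theorem}

The criterion involves neither the twists of $\langle X\rangle$ nor the associativity constraints of the two categories. For example, every anyon with $\FPdim(X)^2\in\Q(\sqrt5)$ is realized exactly by one nearest-neighbor gate on a chain whose sites are objects of the Fibonacci category. Frobenius--Perron dimensions are cyclotomic integers \cite[Corollary~8.54]{ENO05}, and hence the Temperley--Lieb categories are sufficient for all anyons.

\begin{corollary}\label{cor:TL}
Let $X$ be a nonzero object of a unitary braided fusion category.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $f$ be the least positive integer with $\FPdim(\langle X\rangle)\in\Q(e^{2\pi i/f})$. For $k\geq1$, the object $X$ has a unitary localization in $SU(2)_k$ if and only if $f$ divides $2(k+2)$.
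\item The object $X$ has a localization in $\Vect$ if and only if $\FPdim(\langle X\rangle)$ is an integer, and then it has a unitary one. In particular, Conjecture~\textup{\ref{conj:RW}} holds.
\end{enumerate}
\end{corollary}

For instance, an object that generates the Drinfeld center of the Haagerup category has $f=13$. Its braid group representations are therefore obtained from a single gate in $SU(2)_{11}$, and this is the least possible level.

\subsection*{A universal site}
Let $\cR$ be the hyperfinite $\mathrm{II}_1$ factor. We write $\tau$ for normalized traces, both on von Neumann algebras and on endomorphism algebras in unitary fusion categories. Projections in $\cR$ have arbitrary real dimensions, and this removes the obstruction of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:hyperfinite}
Let $X$ be a nonzero object of a unitary braided fusion category. There is a unitary $R\in\cR\vn\cR$ that satisfies the Yang--Baxter equation, such that for every $n\geq2$ the homomorphism $\rho^R_n\colon\C B_n\to\cR^{\vn n}$ has the same kernel as $\rho^X_n$, and
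\begin{equation}\label{eq:character}
\tau\bigl(\rho^R_n(b)\bigr)=\tau\bigl(\rho^X_n(b)\bigr),\qquad b\in B_n .
\end{equation}
\end{theorem}

Letting $\cR$ act on $L^2(\cR)$, we obtain a unitary Yang--Baxter operator on a separable Hilbert space that localizes $X$. The closest earlier result is due to Bunner and Jones, who showed that anyon chains become tensor products after infinite-dimensional ancillas are added \cite{BJ26}. In Theorem~\ref{thm:hyperfinite} the algebra of a site is finite, the trace is preserved, and the gate acts on exactly two sites.

Rowell and Wang conjectured that a finite-dimensional unitary Yang--Baxter operator of finite order has finite braid group images modulo scalars \cite[Conjecture~3.1]{RW12}. See \cite{GR26} for a refinement and for recent evidence. Theorem~\ref{thm:hyperfinite} shows that the analogous statement over $\cR$ is false. It also gives approximate solutions in finite dimension.

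\begin{corollary}\label{cor:universal}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a unitary Yang--Baxter operator of order $10$ in $\cR\vn\cR$ that localizes the Fibonacci anyon. For $n\geq3$ its braid group images are not virtually abelian.
\item For $X$ as in Theorem~\textup{\ref{thm:hyperfinite}}, there are unitaries $R_k$ on $\C^{2^k}\otimes\C^{2^k}$ whose defect in the Yang--Baxter equation tends to zero in the normalized Hilbert--Schmidt norm, and such that the normalized trace of each braid word $b$, evaluated at $R_k$, tends to $\tau(\rho^X_n(b))$. If $\FPdim(\langle X\rangle)$ is not an integer, then no exact finite-dimensional unitary solution has these limits as its normalized traces.
\end{enumerate}
\end{corollary}

We do not settle the finite image conjecture in finite dimension, nor the Property~F conjecture. Our proof of necessity uses unitarity, and it does not give the converse of Galindo's theorem for categories that are not unitary.

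\subsection*{The main construction}
Both existence statements follow from a result about fusion categories that involves no braiding. A \emph{target} is a monoidal $C^*$-category with a multiplicative trace (Subsection~\ref{subsec:targets}). Unitary fusion categories are targets, and so is a category $\cM_\cR$ made of projections over the tensor powers of $\cR$.

\begin{theorem}\label{thm:towers}
Let $T$ be a nonzero object of a unitary fusion category $\cA$. Let $\cM$ be either a unitary fusion category with $\K(\cA)\subseteq\K(\cM)$, or the category $\cM_\cR$. There are a nonzero object $W$ of $\cM$ and injective unital $*$-homomorphisms $\Phi_n\colon\End_\cA(T^{\otimes n})\to\End_\cM(W^{\otimes n})$, $n\geq1$, such that
\begin{equation}\label{eq:compatible}
\Phi_{n+k}(f\otimes g)=\Phi_n(f)\otimes\Phi_k(g),\qquad \tau\bigl(\Phi_n(f)\bigr)=\tau(f).
\end{equation}
For $\cM=\cM_\cR$, we have $\End(W)\cong\cR$ and $\End(W^{\otimes n})=\End(W)^{\vn n}$.
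\end{theorem}

For $\cM=\Vect$ such homomorphisms were constructed by Galindo from the regular object of an integral category \cite[Section~3]{Gal26}. The idea of nesting one block inside the first auxiliary strand of another is his. In our setting the regular object does not exist. We replace its multiplicities by objects of $\cM$, which we find by an approximation argument in the Grothendieck ring. We then arrange the nesting in such a way that two objects of $\cM$ never have to be interchanged.

\subsection*{The obstruction}
The difficulty in the converse is that the braids can generate a small subalgebra of $\End_\cC(X^{\otimes n})$, and this subalgebra can have many traces. We isolate one number on which all the relevant traces agree. Let $z_n$ be the projection onto the part of $X^{\otimes n}$ that braids trivially with $X$. We show that there is a fixed nonzero projection $e$, a linear combination of braids, such that $z_n\otimes e$ is a linear combination of braids for every $n$ (Section~\ref{sec:detector}). A localization in $\cD$ assigns to $z_n\otimes e$ a number $s_n\in\K(\cD)$. The locality of $R$ makes the sequence $(s_n)$ linearly recurrent, and hence its Ces\`aro limit lies in $\K(\cD)$. An ergodic argument identifies this limit, up to a nonzero factor in $\K(\cD)$, with $1/\FPdim(\langle X\rangle)$ (Section~\ref{sec:obstruction}). The averaging over strands used there is modeled on the noncommutative de Finetti theorems of K\"ostler and of Gohm and K\"ostler \cite{Kos10,GK09}. We prove directly what we need.

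\subsection*{Knot invariants}
Suppose that $X$ is simple, with dimension $d$ and twist $\theta_X$. Then the localizations that we construct in fusion categories also satisfy \eqref{eq:character}. If the closure of $b\in B_n$ is a knot and $w(b)$ is the exponent sum, the Reshetikhin--Turaev invariant of the zero-framed knot \cite{RT90} is $\theta_X^{-w(b)}\Tr(\rho^X_n(b))$. Therefore
\[
\RT_X(\widehat b)=\theta_X^{-w(b)}\,d^{\,n}\,\tau\bigl(\rho^R_n(b)\bigr).
\]
Thus each of these invariants is computed by one unitary gate in a Temperley--Lieb category, and also by one unitary gate in $\cR\vn\cR$. This includes the Jones polynomial at $e^{2\pi i/r}$ for every $r\geq3$.

Section~\ref{sec:prelim} fixes the notation. Sections~\ref{sec:regular} and~\ref{sec:existence} prove Theorem~\ref{thm:towers} and the existence of localizations. Sections~\ref{sec:detector} and~\ref{sec:obstruction} prove the converse, and the last subsection assembles the results stated above.

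\section{Preliminaries}\label{sec:prelim}

This section collects the conventions and two standard facts, Lemmas~\ref{lem:perron} and~\ref{lem:kirby}. Our reference for fusion categories is \cite{EGNO15}. We suppress associativity and distributivity isomorphisms, all of which are unitary.

\subsection{Dimension fields}
We denote by $\cO(\cC)$ a set of representatives of the simple objects of a fusion category $\cC$, and we put $d_V:=\FPdim(V)$. The element $r_\cC:=\sum_{Y\in\cO(\cC)}d_Y[Y]$ of $K_0(\cC)\otimes\R$ satisfies
\begin{equation}\label{eq:regular}
r_\cC\,[V]=[V]\,r_\cC=d_V\,r_\cC .
\end{equation}
Each simple object of $\langle V\rangle$ is a constituent of a tensor power of $V$ \cite[Lemma~2.1]{Gal26}. The next lemma is a well-known property of Perron numbers; see \cite{GS19}.

\begin{lemma}\label{lem:perron}
For every nonzero object $V$ of a fusion category, $\K(\langle V\rangle)=\Q(d_V)$.
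\end{lemma}

\begin{proof}
Let $\gamma$ be an automorphism of $\overline\Q$ that fixes $d_V$. For a simple object $Y$, the number $\gamma(d_Y)$ is an eigenvalue of the fusion matrix of $Y$, so $|\gamma(d_Y)|\leq d_Y$. Write $V^{\otimes n}\cong\bigoplus_Yn_YY$. Then $\sum_Yn_Y\gamma(d_Y)=\sum_Yn_Yd_Y$, which forces $\gamma(d_Y)=d_Y$ whenever $n_Y>0$.
\end{proof}

\subsection{Traces and transparent objects}
A unitary fusion category carries its canonical spherical trace $\Tr$, with $\Tr(\id_V)=d_V$. We put $\tau:=d_V^{-1}\Tr$ on $\End(V)$. The normalized left and right partial traces are conditional expectations that preserve $\tau$. We write $\tr_Y\colon\End(Y\otimes V)\to\End(V)$ for the left one.

A braiding on a unitary fusion category is unitary \cite[Theorem~3.2]{Gal14}. The normalized right partial trace of $c_{X,X}^{\pm1}$ is $d_X^{-1}\theta_X^{\pm1}$, where the twist $\theta_X\in\End(X)$ is unitary.

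An object $Z$ of a braided fusion category $\cC$ is \emph{transparent} if $c_{Z,Y}c_{Y,Z}=\id$ for all $Y$. If $\cC=\langle X\rangle$, it suffices to check this for $Y=X$. The transparent objects form a symmetric fusion subcategory $\cC'$, and $\FPdim(\cC')$ is an integer by Deligne's theorem \cite[Section~9.9]{EGNO15}. The following formula is due to M\"uger \cite{Mug03}.

\begin{lemma}\label{lem:kirby}
In a unitary braided fusion category $\cC$, the projection onto the sum of the transparent simple subobjects of $V$ is
\[
\sum_{Y\in\cO(\cC)}\frac{d_Y^2}{\FPdim(\cC)}\,\tr_Y(c_{V,Y}c_{Y,V}).
\]
\end{lemma}

\begin{proof}
By naturality we may assume that $V$ is simple. The map $\chi(Y):=d_Y\,\tau(c_{V,Y}c_{Y,V})$ is a character of $K_0(\cC)$ \cite[Section~8.13]{EGNO15}, and the displayed scalar is $\chi(r_\cC)/\FPdim(\cC)$. By \eqref{eq:regular}, it is $1$ if $\chi=\FPdim$ and $0$ otherwise. A unitary with normalized trace $1$ is the identity, so $\chi=\FPdim$ precisely when $V$ is transparent.
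\end{proof}

\subsection{Targets}\label{subsec:targets}
A \emph{target} is a strict monoidal $C^*$-category $\cM$ with finite direct sums, together with faithful positive functionals $\Tr\colon\End(M)\to\C$ such that
\[
\Tr(fg)=\Tr(gf),\qquad\Tr(f\otimes g)=\Tr(f)\Tr(g)
\]
whenever these expressions make sense. We put $\dim M:=\Tr(\id_M)$ and $\tau:=\Tr/\dim M$. By polar decomposition, isomorphic objects of $\cM$ are unitarily isomorphic.

The target $\cM_\cR$ is defined as follows. Its objects are finite direct sums of pairs $(k,p)$, where $k\geq0$ and $p$ is a projection in a matrix algebra over $\cR^{\vn k}$, with $\cR^{\vn0}=\C$. We call $k$ the \emph{degree}. The morphisms from $(k,p)$ to $(k,q)$ are the matrices $x$ over $\cR^{\vn k}$ with $qxp=x$, and there are no nonzero morphisms between different degrees. We put $(k,p)\otimes(l,q):=(k+l,p\otimes q)$, and $\Tr(x)$ is the sum of the normalized traces of the diagonal entries. Since $\cR^{\vn k}$ is a factor, objects of the same degree and the same dimension are isomorphic. In each degree $k\geq1$, every positive real number is the dimension of an object.

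\section{Regular families and tensor powers}\label{sec:regular}

In this section $\cA$ is a unitary fusion category and $\cM$ is a target. We introduce a substitute for the regular object of $\cA$, and we derive from it the homomorphisms of Theorem~\ref{thm:towers}. The letters $i,j,l$ in the next definition and lemma denote elements of $\cO(\cA)$, and $N_{il}^j$ is the multiplicity of $j$ in $i\otimes l$.

\begin{definition}
A \emph{regular family} for $\cA$ in $\cM$ is a family $(h_j)_{j\in\cO(\cA)}$ of nonzero objects of $\cM$ such that
\begin{equation}\label{eq:family}
h_j\otimes h_i\cong\bigoplus_lN_{il}^j\;h_l\otimes h_\one\qquad\text{for all }i,j.
\end{equation}
\end{definition}

No coherence is required of these isomorphisms. Fix a regular family and put $\kappa:=\dim h_\one$. Take dimensions in \eqref{eq:family}, multiply by $d_j$ and sum over $j$. This gives
\begin{equation}\label{eq:dimh}
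\dim h_i=\kappa\,d_i .
\end{equation}

Let $\cN$ be the category of finite direct sums of symbols $V\boxtimes M$, with $V\in\cA$ and $M\in\cM$, where
\[
\Hom(V\boxtimes M,V'\boxtimes M'):=\Hom_\cA(V,V')\otimes\Hom_\cM(M,M').
\]
We give $\cN$ the product trace and the monoidal structure
\[
(V\boxtimes M)*(V'\boxtimes M'):=(V\otimes V')\boxtimes(M'\otimes M).
\]
Notice the order in the second factor. We abbreviate $V\boxtimes\one$ to $V$ and $\one\boxtimes M$ to $M$. Then $V*M=M*V$, naturally in both variables, and $M*M'=M'\otimes M$.

Define a $*$-functor $H\colon\cA\to\cM$ by letting $H(V)$ be the direct sum over $j$ of copies of $h_j$ with multiplicity space $\Hom_\cA(j,V)$. Extend it additively to $\cN$ by $H(V\boxtimes M):=H(V)\otimes M$. Then
\begin{equation}\label{eq:module}
H(M*P)=H(P)\otimes M\qquad(M\in\cM,\ P\in\cN),
\end{equation}
and likewise for morphisms. Finally, put
\[
\Omega:=\bigoplus_jj\boxtimes h_j,\qquad\Omega_1:=\bigoplus_jj\boxtimes(h_j\otimes h_\one).
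\]

\begin{lemma}\label{lem:Gamma}
The functor $H$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every endomorphism $x$ in $\cN$, we have $\Tr H(x)=\kappa\Tr x$.
\item There are unitaries $\Gamma_P\colon P*\Omega_1\to H(P)*\Omega$, natural in $P\in\cN$, such that $\Gamma_{M*P}=\id_M*\Gamma_P$ for $M\in\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $x=\id_j$ this is \eqref{eq:dimh}. Both sides are traces and $\cA$ is semisimple, so the identity holds for all endomorphisms in $\cA$. It extends to $\cN$ because the trace of $\cM$ is multiplicative.

(b) For a simple object $i$ we have
\[
i*\Omega_1\cong\bigoplus_jj\boxtimes\Bigl(\bigoplus_lN_{il}^j\;h_l\otimes h_\one\Bigr),\qquad
H(i)*\Omega=\bigoplus_jj\boxtimes(h_j\otimes h_i).
\]
By \eqref{eq:family} we can choose a unitary $\Gamma_i$ between these objects. Both sides are $*$-functors on $\cA$, and the orthogonal decomposition into simple objects extends the $\Gamma_i$ to a natural unitary $\Gamma_V$, $V\in\cA$. Put $\Gamma_{V\boxtimes M}:=\id_M*\Gamma_V$. Its target is $M*H(V)*\Omega=H(V\boxtimes M)*\Omega$. It is natural in $V$ and in $M$, and its additive extension has the required properties.
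\end{proof}

For $n\geq1$ put
\[
Q_n:=\Omega*\Omega_1^{*(n-1)},\qquad F_n(A):=H(A*Q_n)\quad(A\in\cA).
\]
Then $F_n\colon\cA\to\cM$ is a $*$-functor. Since $Q_{n+k}=Q_k*\Omega_1*\Omega_1^{*(n-1)}$, for objects $A$ and $B$ of $\cA$ we have a unitary
\[
\gamma^{n,k}_{A,B}:=\id_A*\Gamma_{B*Q_k}*\id\colon\ A*B*Q_{n+k}\longrightarrow A*F_k(B)*Q_n=F_k(B)*A*Q_n .
\]
By \eqref{eq:module}, its image under $H$ is a unitary
\[
J^{n,k}_{A,B}:=H(\gamma^{n,k}_{A,B})\colon F_{n+k}(A\otimes B)\longrightarrow F_n(A)\otimes F_k(B).
\]

\begin{theorem}\label{thm:J}
The unitaries $J^{n,k}_{A,B}$ are natural in $A$ and $B$. For $n,k,l\geq1$ and $A,B,C\in\cA$ they satisfy
\[
(J^{n,k}_{A,B}\otimes\id)\,J^{n+k,l}_{A\otimes B,C}=(\id\otimes J^{k,l}_{B,C})\,J^{n,k+l}_{A,B\otimes C}.
\]
\end{theorem}

\begin{proof}
Naturality in $A$ is the interchange law, and naturality in $B$ follows from that of $\Gamma$.

Apply the naturality of $\Gamma$ to the morphism $\gamma^{k,l}_{B,C}$, which goes from $P:=B*C*Q_{k+l}$ to $F_l(C)*B*Q_k$. By Lemma~\ref{lem:Gamma}(b), this gives
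\[
(\id_{F_l(C)}*\Gamma_{B*Q_k})\,(\gamma^{k,l}_{B,C}*\id_{\Omega_1})=(J^{k,l}_{B,C}*\id_\Omega)\,\Gamma_P .
\]
Multiply this identity by $A$ on the left and by $\Omega_1^{*(n-1)}$ on the right, and move the objects of $\cM$ past $A$. Since $\id_A*\gamma^{k,l}_{B,C}*\id_{\Omega_1^{*n}}=\gamma^{n+k,l}_{A\otimes B,C}$, we obtain
\[
(\id_{F_l(C)}*\gamma^{n,k}_{A,B})\,\gamma^{n+k,l}_{A\otimes B,C}=(J^{k,l}_{B,C}*\id_{A*Q_n})\,\gamma^{n,k+l}_{A,B\otimes C}.
\]
Now apply $H$ and use \eqref{eq:module}.
\end{proof}

\begin{corollary}\label{cor:Phi}
Let $T$ be a nonzero object of $\cA$, and put $W:=F_1(T)$. Then $W\neq0$, and there are injective unital $*$-homomorphisms $\Phi_n\colon\End_\cA(T^{\otimes n})\to\End_\cM(W^{\otimes n})$ that satisfy \eqref{eq:compatible}.
\end{corollary}

\begin{proof}
Define unitaries $J_n\colon F_n(T^{\otimes n})\to W^{\otimes n}$ by $J_1:=\id$ and $J_{n+1}:=(J_n\otimes\id_W)J^{n,1}_{T^{\otimes n},T}$. Induction on $k$ and Theorem~\ref{thm:J} give
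\[
J_{n+k}=(J_n\otimes J_k)\,J^{n,k}_{T^{\otimes n},T^{\otimes k}} .
\]
Put $\Phi_n(f):=J_nF_n(f)J_n^*$. The first identity in \eqref{eq:compatible} follows from the last display and the naturality of $J^{n,k}$. By Lemma~\ref{lem:Gamma}(a), $\Tr\Phi_n(f)=\kappa\dim(Q_n)\Tr f$. Hence $W\neq0$, and $\Phi_n$ preserves normalized traces. It is injective because the traces are faithful.
\end{proof}

\section{Existence of localizations}\label{sec:existence}

We now produce regular families in the two kinds of targets, and we apply them to braided categories. Both constructions use the identity $\sum_lN_{il}^jd_l=d_id_j$, which is a restatement of \eqref{eq:regular}.

\subsection{Regular families}

\begin{proposition}\label{prop:family}
Let $\cA$ be a unitary fusion category.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\cD$ is a unitary fusion category with $\K(\cA)\subseteq\K(\cD)$, then $\cA$ has a regular family in $\cD$.
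\item The category $\cA$ has a regular family in $\cM_\cR$ that consists of objects of degree one.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The algebra $G:=K_0(\cD)\otimes\Q$ is semisimple \cite[Section~3.1]{EGNO15}, and $\FPdim$ maps it onto $\K(\cD)$. Hence there is a central idempotent $\varepsilon\in G$ such that $\FPdim$ restricts to a ring isomorphism $\varepsilon G\to\K(\cD)$. Let $s$ be the inverse isomorphism. By hypothesis, $s(d_j)$ is defined for all $j\in\cO(\cA)$.

Consider the set $U$ of all $y\in\varepsilon G\otimes\R$ such that, for every $j$, all the coefficients of $y\,s(d_j)$ in the basis $\cO(\cD)$ are strictly positive. This set is open. By \eqref{eq:regular}, we have $r_\cD\,\varepsilon=r_\cD$ and $r_\cD\,s(d_j)=d_j\,r_\cD$. Thus $r_\cD\in U$. Therefore $U$ contains a rational point, which is $s(x)$ for some $x\in\K(\cD)$.

After multiplying $x$ by a positive integer, each $s(xd_j)$ is the class of a nonzero object $h_j$ of $\cD$. Then
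\[
[h_j][h_i]=s(x^2d_id_j)=\sum_lN_{il}^j\,s(x^2d_l)=\sum_lN_{il}^j\,[h_l][h_\one].
\]
Since $\cD$ is semisimple, this is \eqref{eq:family}.

(b) Let $h_j$ have degree one and dimension $d_j$. Both sides of \eqref{eq:family} have degree two and dimension $d_id_j$, and hence they are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:towers}}]
Combine Proposition~\ref{prop:family} with Corollary~\ref{cor:Phi}. For $\cM=\cM_\cR$, the object $W=\bigoplus_jH(T\otimes j)\otimes h_j$ has degree two, so we may write $W=(2,p)$. Then $\End(W)$ is a nonzero corner of a matrix algebra over $\cR\vn\cR$, which is isomorphic to $\cR$. Moreover, $\End(W^{\otimes n})$ is the corner given by $p^{\otimes n}$, which is $\End(W)^{\vn n}$.
\end{proof}

\subsection{Yang--Baxter operators}
Let $S$ be a unitary Yang--Baxter operator on the object $T$ of Theorem~\ref{thm:towers}, and put $R:=\Phi_2(S)$. By \eqref{eq:compatible}, $\Phi_n(\rho^S_n(\sigma_i))=\rho^R_n(\sigma_i)$. Hence $R$ is a unitary Yang--Baxter operator, and
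\begin{equation}\label{eq:transfer}
\rho^R_n=\Phi_n\circ\rho^S_n .
\end{equation}
In particular, $\rho^R_n$ and $\rho^S_n$ have the same kernel and the same normalized trace.

\begin{theorem}\label{thm:sufficiency}
Let $X$ be a nonzero object of a unitary braided fusion category $\cC$, and let $\cD$ be a unitary fusion category. If $d_Y^2\in\K(\cD)$ for every simple constituent $Y$ of $X$, then $X$ has a unitary localization in $\cD$. If $X$ is simple, the localization can be chosen to satisfy \eqref{eq:character}.
\end{theorem}

\begin{proof}
Write $X=X_1\oplus\dots\oplus X_m$, with each $X_a$ simple. Let $Z_a\in\cC^{\boxtimes m}$ be the object that has $X_a$ in the $a$-th factor and $\one$ in the others. Then $Z_a\otimes Z_b=Z_b\otimes Z_a$ for all $a$ and $b$. Put
\[
T:=\bigoplus_aX_a\boxtimes Z_a\in\cC\boxtimes\cC^{\boxtimes m},\qquad
S:=\bigoplus_{a,b}c_{X_a,X_b}\boxtimes\id_{Z_a\otimes Z_b}\in\End(T\otimes T).
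\]
For $\nu=(\nu_1,\dots,\nu_m)$ with sum $n$, let $X^\nu\subseteq X^{\otimes n}$ be the sum of the products $X_{a_1}\otimes\dots\otimes X_{a_n}$ in which each index $a$ occurs $\nu_a$ times. This summand is invariant under $B_n$. Put $Z^\nu:=X_1^{\otimes\nu_1}\boxtimes\dots\boxtimes X_m^{\otimes\nu_m}$. Then
\[
T^{\otimes n}=\bigoplus_\nu X^\nu\boxtimes Z^\nu,\qquad
\rho^S_n(\sigma_i)=\bigoplus_\nu\rho^X_n(\sigma_i)|_{X^\nu}\boxtimes\id_{Z^\nu}.
\]
Thus $S$ is a unitary Yang--Baxter operator, and $\rho^S_n$ has the same kernel as $\rho^X_n$. If $m=1$, they also have the same normalized trace.

Since $d_T=\sum_ad_{X_a}^2\in\K(\cD)$, Lemma~\ref{lem:perron} gives $\K(\langle T\rangle)\subseteq\K(\cD)$. Apply Theorem~\ref{thm:towers} with $\cA=\langle T\rangle$, and use \eqref{eq:transfer}.
\end{proof}

\section{Detecting transparent charges with braids}\label{sec:detector}

In this section and the next, $X$ is a nonzero object of a unitary braided fusion category, and we put
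\[
\cC:=\langle X\rangle,\qquad d:=d_X,\qquad E_n:=\End_\cC(X^{\otimes n}),\qquad A_n:=\rho^X_n(\C B_n).
\]
The algebra $A_n$ is a $C^*$-subalgebra of $E_n$. We embed $E_n$ in $E_{n+1}$ by adding a strand on the right, and we use the same letter for a braid and for its image. Let $z_n\in E_n$ be the projection onto the transparent part of $X^{\otimes n}$. The goal of the section is Proposition~\ref{prop:detector}.

\subsection{The growth of the braid algebras}
The first lemma says that $A_n$ has the same exponential growth as $E_n$. It is a finite-dimensional form of the relation between the statistics parameter and the index in the theory of superselection sectors \cite{Lon89}.

\begin{lemma}\label{lem:growth}
For $n\geq1$,
\[
\dim A_{n+1}\geq\frac{d^2(n+1)}{n+d^2}\,\dim A_n .
\]
In particular, $\liminf_n(\dim A_n)^{1/n}\geq d^2$.
\end{lemma}

\begin{proof}
Let $\mathbb E\colon E_{n+1}\to A_n$ be the conditional expectation that preserves $\tau$. It is a contraction, and it factors through the partial trace over the last strand. Hence $\|\mathbb E(\sigma_n^{\pm1})\|\leq d^{-1}$.

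Put $g_j:=\sigma_j\sigma_{j+1}\cdots\sigma_n$ for $1\leq j\leq n$, and $g_{n+1}:=1$. The braid relations give $g_j^{-1}\sigma_i=\sigma_{i-1}g_j^{-1}$ for $j<i\leq n$. Hence, for $j<l$,
\[
g_j^{-1}g_l=(\sigma_{l-1}\cdots\sigma_{n-1})\,\sigma_n^{-1}\,(\sigma_{n-1}^{-1}\cdots\sigma_j^{-1}).
\]
The factors in parentheses belong to $B_n$. Therefore $\|\mathbb E(g_j^{-1}g_l)\|\leq d^{-1}$ for all $j\neq l$.

Give the algebras the inner product $\tau(a^*a')$, and consider
\[
\Psi\colon A_n^{\oplus(n+1)}\longrightarrow A_{n+1},\qquad(a_j)_j\longmapsto\sum_jg_ja_j .
\]
The $(j,l)$ block of the positive operator $G:=\Psi^*\Psi$ is left multiplication by $\mathbb E(g_j^{-1}g_l)$ on $A_n$. For the ordinary trace of linear operators we get
\[
\tr G=(n+1)\dim A_n,\qquad\tr G^2\leq(n+1)(1+nd^{-2})\dim A_n .
\]
The assertion follows from $\dim A_{n+1}\geq\rank G\geq(\tr G)^2/\tr G^2$.
\end{proof}

\subsection{Loops around single strands}
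For an object $V$, let the generators $\sigma_i$ act on the copies of $X$ in $V\otimes X^{\otimes n}$. Define unitaries
\[
u_1:=(c_{X,V}c_{V,X})\otimes\id,\qquad u_{j+1}:=\sigma_ju_j\sigma_j^{-1}.
\]
They are the images of the standard generators of the pure braid group in which the strand $V$ encircles the $j$-th strand $X$. The braid relations give the following facts.
\begin{enumerate}[label=\textup{(U\arabic*)}]
\item The generator $\sigma_i$ commutes with $u_j$ for $j\neq i,i+1$, and it commutes with $u_iu_{i+1}$. In particular, $B_n$ normalizes the group generated by $u_1,\dots,u_n$.
\item We have $u_n=w^{-1}\bigl(\id_{X^{\otimes(n-1)}}\otimes c_{X,V}c_{V,X}\bigr)w$, where $w:=c_{V,X^{\otimes(n-1)}}\otimes\id_X$.
\item We have $u_1u_2\cdots u_n=c_{X^{\otimes n},V}\,c_{V,X^{\otimes n}}$.
\end{enumerate}
For a simple object $V=Y$, let $p_{Y,n}\in\End(Y\otimes X^{\otimes n})$ be the projection onto the kernel of
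\[
L_{Y,n}:=\sum_{j=1}^n(u_j-1)^*(u_j-1).
\]
It commutes with $\id_Y\otimes A_n$ by (U1). It is the identity when $Y$ is transparent.

\begin{lemma}\label{lem:small}
If the simple object $Y$ is not transparent, then there is a number $\pi_Y<1$ such that $\tau(p_{Y,n})\leq\pi_Y^n$ for all $n$.
\end{lemma}

\begin{proof}
Let $q_j$ be the projection onto the kernel of $u_j-1$, and put $\pi_Y:=\tau(q_1)$. Then $\pi_Y<1$ because $u_1\neq1$. Since $Y$ is simple, (U2) shows that the normalized partial trace of $q_n$ over the $n$-th strand is the scalar $\pi_Y$. For $x:=q_n\cdots q_1$, induction gives $\tau(x^*x)=\pi_Y^n$. The positive operator $x^*x$ is the identity on the range of $p_{Y,n}$, and hence $p_{Y,n}\leq x^*x$.
\end{proof}

An \emph{$N$-pattern} is a formal linear combination of words in the letters $u_1^{\pm1}$ and $\sigma_1^{\pm1},\dots,\sigma_{N-1}^{\pm1}$. A pattern $b$ has a value $b(V)\in\End(V\otimes X^{\otimes N})$ for every object $V$, and this value is natural in $V$. For $V=X^{\otimes n}$, the value is the image of the element $b^{(n)}\in\C B_{n+N}$ obtained by the substitution
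\begin{equation}\label{eq:cable}
u_1\longmapsto\sigma_n\cdots\sigma_2\sigma_1^2\sigma_2\cdots\sigma_n,\qquad\sigma_i\longmapsto\sigma_{n+i}.
\end{equation}

\begin{proposition}\label{prop:detector}
There are an integer $N\geq1$, a nonzero projection $e\in A_N$ and an $N$-pattern $b$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every simple object $Y$ that is not transparent, $(\id_Y\otimes e)\,p_{Y,N}=0$.
\item For every $n\geq1$, we have $\rho^X_{n+N}(b^{(n)})=z_n\otimes e$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) If all the simple objects are transparent, take $N=1$ and $e=1$. Otherwise, let $P_N$ be the direct sum of the ranges of the projections $p_{Y,N}$, over the simple objects $Y$ that are not transparent. The algebra $A_N$ acts on $P_N$. By Lemma~\ref{lem:small}, there are constants $C$ and $\pi<1$ such that
\[
\dim\End(P_N)\leq\FPdim(P_N)^2\leq C(\pi d)^{2N}.
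\]
By Lemma~\ref{lem:growth}, the $*$-homomorphism $A_N\to\End(P_N)$ is not injective for large $N$. Fix such an $N$, and let $e$ be the unit of the kernel.

(b) The set $\cO(\cC)$ is finite. Hence one polynomial, equal to $1$ at $0$ and to $0$ at the other eigenvalues, takes $L_{Y,N}$ to $p_{Y,N}$ for all simple $Y$ simultaneously. Since $u_j^*=u_j^{-1}$, there is a pattern $b$ with $b(Y)=(\id_Y\otimes e)\,p_{Y,N}$ for all simple $Y$. This value is $\id_Y\otimes e$ if $Y$ is transparent, and it is zero otherwise. Naturality gives $b(X^{\otimes n})=z_n\otimes e$.
\end{proof}

\section{The dimension field obstruction}\label{sec:obstruction}

We keep the notation of Section~\ref{sec:detector}, and we fix $N$, $e$ and $b$ as in Proposition~\ref{prop:detector}. Let $(W,R)$ be a localization of $X$ in a unitary fusion category $\cD$. We do not assume that $R$ is unitary. Since the kernels agree, the formula
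\[
t\bigl(\rho^X_n(a)\bigr):=\tau\bigl(\rho^R_n(a)\bigr),\qquad a\in\C B_n,
\]
defines a normalized trace $t$ on $A_\infty:=\bigcup_nA_n$. It satisfies
\begin{equation}\label{eq:mult}
t(a\otimes a')=t(a)\,t(a')\qquad(a\in A_n,\ a'\in A_k).
\end{equation}
A nonzero projection $p\in A_n$ corresponds to a nonzero idempotent in $\End_\cD(W^{\otimes n})$. If $P$ is the range of this idempotent, then $t(p)=d_P/d_W^{\,n}$. Thus $t(p)$ is a positive element of $\K(\cD)$, and $t$ is a faithful tracial state on each $A_n$. By Proposition~\ref{prop:detector}(b), we may define
\[
s_n:=t(z_n\otimes e)\in\K(\cD).
\]
We study this sequence in two ways. The first uses the locality of $R$, and the second uses only the positivity of $t$ and \eqref{eq:mult}.

\subsection{A linear recurrence}

\begin{lemma}\label{lem:recurrence}
The series $\sum_{n\geq1}s_nx^n$ is a rational function with coefficients in $\K(\cD)$.
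\end{lemma}

\begin{proof}
Let $\beta$ be a word that occurs in the pattern $b$, and let $\ell$ be the number of its letters $u_1^{\pm1}$. We compute $\Tr\rho^R_{n+N}(\beta^{(n)})$ with the graphical calculus of the spherical category $\cD$. Draw each box $R^{\pm1}$ as a crossing. Close the first $n$ strands on the left, and close the others on the right.

By \eqref{eq:cable}, the first $n$ strands never cross each other, and they close to $n$ nested circles. Each letter $u_1^{\pm1}$ contributes an arc that crosses all these circles inward and then outward. Cut the plane along $n+1$ curves parallel to the circles, in such a way that each of the $n$ resulting annuli contains one circle. Every cut meets the diagram in $2\ell$ points. The inner disc contains $\ell$ arcs and no box. Neither the inner disc nor the outer region depends on $n$. All the annuli contain the same diagram, with $2\ell$ boxes $R^{\pm1}$.

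Thus the inner disc defines a vector $v$ in the finite-dimensional space $\Hom_\cD(\one,(W\otimes W^*)^{\otimes\ell})$, each annulus defines the same operator $\Theta$ on this space, and the outer region defines a linear form $\lambda$. We obtain
\[
\Tr\rho^R_{n+N}(\beta^{(n)})=\lambda(\Theta^nv).
\]
Dividing by $d_W^{\,n+N}$ and summing over the words of $b$, we see that $(s_n)$ satisfies a linear recurrence with constant complex coefficients. These coefficients solve a system of linear equations over $\K(\cD)$, and hence they can be chosen in $\K(\cD)$.
\end{proof}

\subsection{The limit}

\begin{proposition}\label{prop:limit}
We have
\[
\lim_{m\to\infty}\frac1m\sum_{n=1}^ms_n=t(e)\,\frac{\FPdim(\cC')}{\FPdim(\cC)} .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. An invariant extension of $t$.} There is a positive central element $\Delta_n\in A_n$ with $t(a)=\tau(\Delta_na)$ for $a\in A_n$. The state $x\mapsto\tau(\Delta_nx)$ on $E_n$ extends $t$, and it is invariant under conjugation by $B_n$. A pointwise limit of these states along a subsequence is a state $\omega$ on $\bigcup_nE_n$ that extends $t$ and is invariant under conjugation by every braid.

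For a simple object $Y$, put $\omega_Y:=\omega\circ\tr_Y$. This is a state on $\bigcup_n\End(Y\otimes X^{\otimes n})$, and it is invariant under conjugation by the braids on the strands $X$. Let $\cH$ be its GNS space, with cyclic vector $\xi_0$.

\emph{Step 2. Averages of $e$.} For $s\geq0$ let $e^{[s]}$ be the copy of $e$ on the strands $s+1,\dots,s+N$. By (U1) and the braid relations, conjugation by $\sigma_{s+1}\cdots\sigma_{s+N}$ sends
\begin{equation}\label{eq:shift}
e^{[s]}\longmapsto e^{[s+1]},\qquad u_j\longmapsto u_{j+1}\quad(s<j\leq s+N).
\end{equation}
Put $\bar e_m:=m^{-1}\sum_{k=0}^{m-1}e^{[kN]}$. By \eqref{eq:mult},
\[
t\bigl((\bar e_m-t(e))^2\bigr)=m^{-1}\bigl(t(e)-t(e)^2\bigr).
\]
Thus $\bar e_m\xi_0\to t(e)\xi_0$. Each element $a\in\End(Y\otimes X^{\otimes n})$ commutes with $e^{[s]}$ for $s\geq n$, so the same convergence holds on $a\xi_0$. Therefore $\bar e_m\to t(e)$ strongly on $\cH$.

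By \eqref{eq:shift} and invariance, $\omega(z_ne^{[s]})$ does not depend on $s\geq n$. Averaging over $s$ gives
\begin{equation}\label{eq:sn}
s_n=t(e)\,\omega(z_n).
\end{equation}

\emph{Step 3. Averages of the loops.} Conjugation by $\sigma_j$ replaces $u_j$ by $u_{j+1}$, and it fixes $u_l$ for $l\neq j,j+1$. Any two increasing sequences of indices of the same length are connected by such replacements and their inverses. Hence
\begin{equation}\label{eq:spread}
\omega_Y(u_{j_1}\cdots u_{j_n})=\omega_Y(u_1\cdots u_n)\qquad(j_1<\dots<j_n).
\end{equation}
In the same way, if $a\in\End(Y\otimes X^{\otimes n})$ and $\xi:=a\xi_0$, then $\operatorname{Re}\langle u_j\xi,u_l\xi\rangle$ takes one value $\alpha$ for all distinct $j,l>n$. For real numbers $c_j$, $j>n$, with finite support and sum zero, this gives
\[
\Bigl\|\sum_jc_ju_j\xi\Bigr\|^2=(\|\xi\|^2-\alpha)\sum_jc_j^2 .
\]
It follows that the averages $u_I:=|I|^{-1}\sum_{j\in I}u_j$, over finite sets $I$, converge strongly to one contraction $U$ on $\cH$ as $|I|\to\infty$.

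Average \eqref{eq:spread} over $j_1\in I_1,\dots,j_n\in I_n$, where $I_1,\dots,I_n$ are consecutive intervals whose lengths tend to infinity. Products of strongly convergent contractions converge strongly, and hence
\begin{equation}\label{eq:power}
\omega_Y(u_1\cdots u_n)=\langle\xi_0,U^n\xi_0\rangle .
\end{equation}

\emph{Step 4. If $Y$ is not transparent, then $U$ has no nonzero fixed vector.} By Proposition~\ref{prop:detector}(a), the projection $\id_Y\otimes e$ vanishes on the kernel of $L_{Y,N}$. The algebra $\End(Y\otimes X^{\otimes N})$ is finite-dimensional, so $\id_Y\otimes e\leq C\,L_{Y,N}$ for some constant $C$. Conjugating as in \eqref{eq:shift} and averaging, we get
\[
\bar e_m\leq\frac Cm\sum_{j=1}^{mN}(u_j-1)^*(u_j-1)=CN\,(2-u_I-u_I^*),\qquad I=\{1,\dots,mN\}.
\]
By Steps 2 and 3, the limit of this inequality is $t(e)\leq CN\,(2-U-U^*)$. If $U\xi=\xi$, then $t(e)\|\xi\|^2\leq0$. Since $t(e)>0$, we conclude that $\xi=0$.

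\emph{Step 5. Conclusion.} By Lemma~\ref{lem:kirby} and (U3),
\[
\omega(z_n)=\sum_{Y\in\cO(\cC)}\frac{d_Y^2}{\FPdim(\cC)}\,\omega_Y(u_1\cdots u_n).
\]
If $Y$ is transparent, the last factor is $1$. If it is not, the Ces\`aro means of this factor tend to zero, by \eqref{eq:power}, Step~4 and the mean ergodic theorem for contractions. Hence the Ces\`aro limit of $\omega(z_n)$ is $\FPdim(\cC')/\FPdim(\cC)$, and \eqref{eq:sn} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:necessity}
If a nonzero object $X$ of a unitary braided fusion category has a localization in a unitary fusion category $\cD$, then $\FPdim(\langle X\rangle)\in\K(\cD)$.
\end{theorem}

\begin{proof}
Ces\`aro convergence implies Abel convergence. Hence the limit in Proposition~\ref{prop:limit} is also the limit of $(1-x)\sum_ns_nx^n$ as $x\to1^-$. By Lemma~\ref{lem:recurrence}, it is the value at $1$ of a rational function over $\K(\cD)$. Therefore
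\[
t(e)\,\FPdim(\cC')/\FPdim(\cC)\in\K(\cD).
\]
The number $t(e)$ is a nonzero element of $\K(\cD)$, and $\FPdim(\cC')$ is a positive integer. Thus $\FPdim(\cC)\in\K(\cD)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Condition (a) implies (b) trivially, and (b) implies (c) by Theorem~\ref{thm:necessity}. Suppose that (c) holds. The object $V:=\bigoplus_{Y\in\cO(\langle X\rangle)}Y\otimes Y^*$ has dimension $\FPdim(\langle X\rangle)$, and each $Y\otimes Y^*$ belongs to $\langle V\rangle$. Lemma~\ref{lem:perron} gives $d_Y^2\in\K(\cD)$, and (d) follows. Finally, (d) implies (a) by Theorem~\ref{thm:sufficiency}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:TL}}]
(a) The category $SU(2)_k$ is generated by an object of dimension $2\cos(\pi/(k+2))$. By Lemma~\ref{lem:perron}, its dimension field is the maximal real subfield of the cyclotomic field of order $2(k+2)$. The real number $\FPdim(\langle X\rangle)$ lies in this field precisely when $f$ divides $2(k+2)$. Apply Theorem~\ref{thm:main}.

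(b) We have $\K(\Vect)=\Q$, and the numbers in conditions (c) and (d) of Theorem~\ref{thm:main} are algebraic integers.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:hyperfinite}}]
Apply Theorem~\ref{thm:towers} with $T=X$ and $\cM=\cM_\cR$, and use \eqref{eq:transfer} with $S=c_{X,X}$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:universal}}]
(a) The braiding of the Fibonacci anyon has the eigenvalues $e^{-4\pi i/5}$ and $e^{3\pi i/5}$, so it has order $10$. Let $R$ be the operator of Theorem~\ref{thm:hyperfinite}. Since the kernels agree, $R$ has the same order, and $\rho^R_n(B_n)\cong\rho^X_n(B_n)$. The group $\rho^X_3(B_3)$ has dense projective image in $PU(2)$ \cite{FLW02}. Hence it is not virtually abelian, and neither are the groups $\rho^X_n(B_n)$, $n\geq3$, that contain it.

(b) The factor $\cR$ is generated by an increasing sequence of subalgebras $M_{2^k}(\C)$. By Kaplansky's density theorem, there are unitaries $R_k\in M_{2^k}(\C)\otimes M_{2^k}(\C)$ with $\|R_k-R\|_2\to0$. The values of a braid word of length $\ell$ at $R_k$ and at $R$ differ by at most $\ell\,\|R_k-R\|_2$ in this norm. This gives the convergence statements.

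An exact finite-dimensional unitary solution $R'$ with the limiting traces would satisfy $\|\rho^{R'}_n(a)\|_2=\|\rho^X_n(a)\|_2$ for all $a\in\C B_n$. It would therefore be a localization of $X$ in $\Vect$, and $\FPdim(\langle X\rangle)$ would be an integer by Corollary~\ref{cor:TL}(b).
\end{proof}

\end{document}
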